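\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Observable sets and classical trajectories]{Observable sets, classical trajectories and Schr\"odinger equations in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the observable sets of $\ii\partial_tu=(-\Delta+V)u$ in $\R^n$ for a large class of potentials of at most quadratic growth. For $n\ge2$ the sets are assumed to be mildly regular; any union of balls of a fixed radius qualifies. First, when $V=0$, such a set is observable if and only if it is thick, in every dimension, and the cost in small time $T$ is at most $e^{C/T}$. This answers a question of Green and Kleinhenz. Second, for each given $T>0$, a set $E$ is observable at time $T$ if and only if, for some $L>0$,
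$$
\inf_{x(\cdot)}\int_0^T|E\cap B(x(t),L)|\dd t>0,
$$
where $x(\cdot)$ runs over the classical trajectories. The admissible potentials include $|x|^\alpha$ with $0<\alpha\le2$ and all harmonic oscillators. For $n=1$, the criterion holds for every measurable set and every potential with bounded second derivative.

As consequences, we find the exact minimal observation time of every measurable subset of $\R$ for $V=|x|^\alpha$, $1<\alpha\le 2$, and we obtain the cost $e^{C/T}$ for every nonempty open subset of a flat torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$. This paper concerns the free Schr\"odinger equation
\begin{equation}\label{free}
\ii\partial_tu=-\Delta u\quad\text{in }\R\times\R^n,\qquad u(0,\cdot)=f\in L^2(\R^n),
\end{equation}
and the equation with a real potential
\begin{equation}\label{pot}
\ii\partial_tu=Hu\quad\text{in }\R\times\R^n,\qquad u(0,\cdot)=f\in L^2(\R^n),\qquad H:=-\Delta+V.
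\end{equation}
We use two conditions on $V$. The first one is always in force.

\smallskip
\textbf{Condition (H).} $V=V_0+V_1$, where $V_0\in C^2(\R^n;\R)$ has a bounded Hessian, and $V_1$ is bounded and uniformly continuous.

\smallskip
\textbf{Condition (H$_\infty$).} In addition, as $|x|\to\infty$, $V_1(x)\to0$ and $\nabla^2V_0(x)$ converges to a positive semidefinite matrix $A$ (possibly $A=0$).

\smallskip
We record some facts about these conditions.
\begin{itemize}
\item The potentials $0$, $|x|^\alpha$ with $0<\alpha\le2$, and $\sum_j\omega_j^2x_j^2$ satisfy (H$_\infty$). For $|x|^\alpha$ with $\alpha<2$, take $V_0$ smooth and equal to $V$ outside the unit ball.
\item Under (H), $H$ is essentially self-adjoint on $C_c^\infty(\R^n)$, by the Faris--Lavine theorem \cite[Section X.5]{RS}. Its domain contains the Schwartz class $\mathscr S$ and is contained in $H^2_{\rm loc}$. Throughout, $u(t)=e^{-\ii tH}f$, and $\|\cdot\|$ is the norm of $L^2(\R^n)$.
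\item For $z=(x,\xi)\in\R^{2n}$, let $\Phi_t(z)=(x_t(z),\xi_t(z))$ solve
\begin{equation}\label{flow}
\dot x_t=2\xi_t,\qquad \dot\xi_t=-\nabla V_0(x_t),\qquad \Phi_0(z)=z.
\end{equation}
The maps $\Phi_t$ preserve Lebesgue measure. They are globally Lipschitz, uniformly for bounded $t$.
\end{itemize}

\subsection{Definitions}
Below, $E\subset\R^n$ is measurable and $B(x,L)$ is the open ball with centre $x$ and radius $L$.
\begin{itemize}
\item[($\mathbf D_1$)] $E$ is \emph{observable at time $T>0$} if there is $C>0$ such that all solutions satisfy
\begin{equation}\label{obs}
\|f\|^2\le C\int_0^T\!\!\int_E|u(t,x)|^2\dd x\dd t .
\end{equation}
It is observable \emph{at some time} (\emph{at any time}) if this holds for some (for every) $T>0$.
\item[($\mathbf D_2$)] $E$ is \emph{thick} if $\inf_{x\in\R^n}|E\cap B(x,L)|>0$ for some $L>0$. A set $E\subset\R$ is \emph{weakly thick} if $\liminf_{r\to+\infty}|E\cap[-r,r]|/r>0$.
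\item[($\mathbf D_3$)] $E$ is \emph{$T$-thick} (along the trajectories of $V$) if there are $L,\gamma>0$ such that
\begin{equation}\label{Tthick}
\int_0^T|E\cap B(x_t(z),L)|\dd t\ge\gamma\quad\text{for all }z\in\R^{2n}.
\end{equation}
\item[($\mathbf D_4$)] $E$ is \emph{solid} if for every $\eta>0$ there are $\delta,R>0$ with the following property: whenever $|E\cap B(x,1)|\ge\eta$, the set $E\cap B(x,R)$ contains a ball of radius $\delta$.
\end{itemize}
The last two notions call for comment.
\begin{itemize}
\item ($\mathbf D_3$) does not depend on the splitting in (H). Two choices of $V_0$ differ by a bounded function with bounded Hessian, hence with bounded gradient. By Gronwall's lemma the two flows stay at a bounded distance on $[0,T]$, and only $L$ is affected.
\item Solidity is a regularity property and does not force $E$ to be large. Every union of balls with radii bounded from below is solid. So is every lattice-periodic set with nonempty interior, and every set for which $\sup_x|\{y\in B(x,1):\dist(y,\partial E)<\delta\}|\to0$ as $\delta\to0$.
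\end{itemize}

\subsection{Aim and motivation}
Huang, Wang and Wang \cite[Theorems 1.1 and 1.2]{HWW} described the observable sets on the line for $V=x^{2m}$, $m=0,1,2,\dots$. Observability at some time is equivalent to thickness for $m=0$ (see also \cite{MP}), and to weak thickness for $m=1$. For $m\ge2$, weak thickness is equivalent to observability at any time. For the Hermite operator in $\R^n$, they treated exteriors of balls and halves of such exteriors, and gave a necessary condition that is not sufficient.

We aim to extend the cases $m=0$ and $m=1$ in three directions: to all dimensions, to general potentials, and to each prescribed time. The characterizations in \cite{HWW} rest on a one-dimensional resolvent estimate and on simple, separated eigenvalues, so another method is needed. Our guide is the heat equation, for which thickness is the right condition in every dimension \cite{EV,WWZZ}. We will carry this fact over to the Schr\"odinger equation, one wave packet at a time.

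\subsection{Main results}
We begin with the free equation.

\begin{theorem}\label{thm1}
Let $n\ge1$ and let $E\subset\R^n$ be solid. For the equation \eqref{free}, the following are equivalent.

\noindent $(i)$ $E$ is thick.

\noindent $(ii)$ $E$ is observable at some time.

\noindent $(iii)$ $E$ is observable at any time, and there is $C>0$ such that
\begin{equation}\label{cost}
\|f\|^2\le e^{C/T}\int_0^T\!\!\int_E|e^{\ii t\Delta}f|^2\dd x\dd t\quad\text{for all }T\in(0,1],\ f\in L^2(\R^n).
\end{equation}
If every ball of radius $R$ contains a ball of radius $\delta$ lying in $E$, then \eqref{cost} holds with $C=C(n,R,\delta)$.
\end{theorem}

We compare this with earlier work.
\begin{itemize}
\item[($\mathbf a_1$)] The necessity of thickness is known \cite{HWW,MP}. For $n=1$, Su, Sun and Yuan \cite{SSY} proved that all measurable thick sets are observable at any time, even with a bounded continuous potential. For $n\ge2$, the sufficient conditions known to us ask for more than thickness. They include periodicity \cite{Ta,LM}, density at scales that shrink at infinity \cite{LY1}, and the geometric control condition or its ``comb'' version \cite{GK}.
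\item[($\mathbf a_2$)] Green and Kleinhenz \cite[Question 1]{GK} ask whether \eqref{free} is observable from every bounded, uniformly continuous weight $a\ge0$ whose averages over all cubes of some fixed size are at least $\eta>0$. The answer is yes, at any time. Indeed, $\{a\ge\eta/2\}$ satisfies the last hypothesis of Theorem \ref{thm1}.
\item[($\mathbf a_3$)] The idea of the proof is as follows. We test $u(t)$ against a small bump moving along a classical trajectory. Up to a phase, the result extends to a bounded holomorphic function of $t$ in the lower half-plane, because the energy in the moving frame is nonnegative. This function is observed while the bump lies in $E$. The two-constants theorem depends only on the \emph{measure} of that set of times, so it is uniform in the speed of the bump. It yields an estimate at imaginary time, where the bump has been smoothed by the heat flow and thickness suffices.

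Analyticity in time is an old tool for unique continuation \cite{Ma}, and reductions to the heat equation appear in \cite{Ph,SSY}. What we believe to be new is their use in each moving frame separately, which treats all frequencies at once.
\end{itemize}

The next theorem allows a potential and decides observability at each time.

\begin{theorem}\label{thm2}
Assume one of the following:

\noindent $(A)$ $n\ge1$, $V$ satisfies {\rm(H$_\infty$)}, and $E\subset\R^n$ is solid;

\noindent $(B)$ $n=1$, $V$ satisfies {\rm(H)}, and $E\subset\R$ is any measurable set.

\noindent Then, for every $T>0$, the set $E$ is observable at time $T$ for \eqref{pot} if and only if it is $T$-thick.
\end{theorem}

\begin{itemize}
\item[($\mathbf b_1$)] The closest earlier result is due to Prouff \cite{Pr}. For smooth confining subquadratic potentials, he relates observability to the time that trajectories spend in the set. His general sufficient condition gives observability from an \emph{enlargement} of the set, which for a thick set may be the whole space. In Theorem \ref{thm2} neither the set nor the time is enlarged.
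\item[($\mathbf b_2$)] On the line, the observable sets for $V=|x|$ were found by Chen, Liu and Liu \cite{CLL}, and those for $V=|x|^\alpha$, $0<\alpha\le2$, by Y.~Wang \cite{Wa}. Case $(B)$ needs no homogeneity, symmetry, monotonicity or lower bound for $V$. Through Lemma \ref{geom} and Theorem \ref{thm4} below, it contains \cite[Theorem 1.1]{HWW} and the case $m=1$ of \cite[Theorem 1.2]{HWW}.
\item[($\mathbf b_3$)] There are two limitations. We do not treat superquadratic potentials. Also, for $n\ge2$ we prove necessity for all measurable sets, but sufficiency only for solid ones. Removing solidity from Theorem \ref{thm1} would give observability on tori from all sets of positive measure. That is known on rectangular two-dimensional tori \cite{BZ19} and, to our knowledge, is open for $n\ge3$ (see \cite{GK}).
\end{itemize}

\subsection{Supplemental results}
The first two statements make \eqref{Tthick} explicit for power potentials.

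\begin{theorem}\label{thm3}
Let $n\ge1$, $V=|x|^\alpha$ with $0<\alpha\le2$, and let $E\subset\R^n$ be solid.

\noindent $(i)$ If $E$ is thick, then it is observable at any time.

\noindent $(ii)$ If $\alpha\le1$ and $E$ is observable at some time, then it is thick.

\noindent $(iii)$ If $\alpha=2$, then $E$ is observable at time $T$ if and only if, for some $L>0$,
$$
\inf_{x,\xi\in\R^n}\int_0^T|E\cap B(x\cos2t+\xi\sin2t,L)|\dd t>0.
$$
\end{theorem}

\begin{theorem}\label{thm4}
Let $n=1$, $V=|x|^\alpha$ with $1<\alpha\le2$, and $T>0$. Put
$$
d_T:=\frac{\alpha T^2}{4}\ \text{ if }\alpha<2,\qquad d_T:=1-\cos(\min\{T,\pi\})\ \text{ if }\alpha=2 .
$$
For $r\ne0$, let $I_T(r)$ be the closed interval with endpoints $r$ and $r-d_T|r|^{\alpha-1}\sgn r$. A measurable set $E\subset\R$ is observable at time $T$ if and only if
\begin{equation}\label{dens}
\liminf_{|r|\to\infty}\frac{|E\cap I_T(r)|}{|I_T(r)|}>0 .
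\end{equation}
\end{theorem}

\begin{theorem}\label{thm5}
Let $\mathbb T=\R^n/\Gamma$ be a flat torus and let $\omega\subset\mathbb T$ be open and nonempty. There is $C>0$ such that
$$
\|f\|^2_{L^2(\mathbb T)}\le e^{C/T}\int_0^T\!\!\int_\omega|e^{\ii t\Delta}f|^2\dd x\dd t\quad\text{for all }T\in(0,1],\ f\in L^2(\mathbb T).
$$
\end{theorem}

\begin{itemize}
\item[($\mathbf c_1$)] For $\alpha=2$ and $T>\pi/2$, condition \eqref{dens} is weak thickness. Thus every weakly thick set is observable at every $T>\pi/2$. A half-line fails \eqref{dens} for $T\le\pi/2$, in agreement with \cite[Theorem 1.4]{HWW}.
\item[($\mathbf c_2$)] Densities at the scale $|r|^{\alpha-1}$ are used in \cite{Wa} to characterize observability at some time and at any time. For $1<\alpha<2$, the minimal time is determined there up to multiplicative constants. Theorem \ref{thm4} determines it exactly.
\item[($\mathbf c_3$)] Observability on tori from open sets goes back to \cite{Ja,Kom}. For a small box in $\R^n/(2\pi\mathbb Z)^n$, the best small-time bound known to us is that of Le Balc'h and Yu \cite{LY2}, an $n$-fold iterated exponential of a power of $1/(T|\omega|)$. We do not track the dependence on $\omega$. The rate $e^{C/T}$ is optimal when $\omega$ is not dense, by Miller's lower bound \cite{Mi}.
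\end{itemize}

\subsection{Plan of the paper}
Section \ref{s2} introduces wave packets and shows that $T$-thickness is necessary. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s3} and \ref{s4}, and the supplemental results in Section \ref{s5}. Appendix \ref{app} contains a local estimate needed for case $(B)$.

\section{Wave packets and a necessary condition}\label{s2}

\subsection{Geometric preliminaries}
For $\delta>0$, define the closed set $E_\delta:=\{x:B(x,\delta)\subset E\}$.

\begin{lemma}\label{geom}
$(i)$ A thick set is $T$-thick for every $T>0$. If $\nabla V_0$ is bounded, a $T$-thick set is thick.

\noindent $(ii)$ A $T$-thick set is $T'$-thick for some $T'<T$.

\noindent $(iii)$ If $E$ is $T$-thick, there are $L,\eta,c>0$ such that the closed set $P:=\{x:|E\cap B(x,L)|\ge\eta\}$ satisfies
\begin{equation}\label{sojourn}
|\{t\in[0,T]:x_t(z)\in P\}|\ge c\quad\text{for all }z\in\R^{2n}.
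\end{equation}
$(iv)$ If $E$ is solid and $T$-thick, then $E_\delta$ is $T$-thick for some $\delta>0$.
\end{lemma}

\begin{proof}
The first part of $(i)$ is clear. For the second, note that $|x_t(x,0)-x|\le T^2\|\nabla V_0\|_\infty$ on $[0,T]$. The integrand in \eqref{Tthick} is at most $|B(0,L)|$. This gives $(ii)$, and also $(iii)$ with $\eta=\gamma/(2T)$ and $c=\gamma/(2|B(0,L)|)$.

For $(iv)$, cover $B(x,L)$ by a fixed number of unit balls and use ($\mathbf D_4$). We obtain $\delta,R>0$ such that $E\cap B(x,R)$ contains a ball of radius $2\delta$ for every $x\in P$. Then $|E_\delta\cap B(x,R)|\ge|B(0,\delta)|$ for $x\in P$, and \eqref{sojourn} applies.
\end{proof}

\subsection{Transport of wave packets}
The material of this subsection is standard; compare \cite{KKI,KT}. Inner products are linear in the first argument. For $z=(x,\xi)$ and $f,\varphi\in L^2(\R^n)$, put
$$
\pi(z)\varphi(y):=e^{\ii\xi\cdot(y-x)}\varphi(y-x),\qquad W_\varphi f(z):=\langle f,\pi(z)\varphi\rangle .
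$$
All $L^2$ norms over subsets of the phase space $\R^{2n}$ refer to the measure $\mathrm d\mu=(2\pi)^{-n}\mathrm dx\dd\xi$. By Plancherel's theorem, for almost every $x$ (for every $x$ if $\varphi$ is bounded),
\begin{equation}\label{planch}
(2\pi)^{-n}\int|W_\varphi f(x,\xi)|^2\dd\xi=\int|f(x+y)|^2|\varphi(y)|^2\dd y .
\end{equation}
In particular,
\begin{equation}\label{moyal}
\|W_\varphi f\|_{L^2(\R^{2n})}=\|\varphi\|\,\|f\| .
\end{equation}
Define
$$
m_x(y):=V(x+y)-V_0(x)-\nabla V_0(x)\cdot y .
$$
By (H), $|m_x(y)|\le C(1+|y|^2)$ uniformly in $x$. Fix $z$ and let $\sigma(s)=\int_0^s(|\xi_\tau|^2-V_0(x_\tau))\dd\tau$. For a $C^1$ curve $v(s)$ in $\mathscr S$, differentiation and \eqref{flow} give
\begin{equation}\label{frame}
(\ii\partial_s-H)\big[e^{\ii\sigma(s)}\pi(\Phi_sz)v(s)\big]=e^{\ii\sigma(s)}\pi(\Phi_sz)\,(\ii\partial_s+\Delta-m_{x_s(z)})v(s).
\end{equation}

\begin{lemma}\label{transport}
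Let $v\in C^1([0,t];\mathscr S)$ and $r_{s,x}:=(\ii\partial_s+\Delta-m_x)v(s)$. Then
$$
\big\|\,|W_{v(t)}u(t)|\circ\Phi_t-|W_{v(0)}f|\,\big\|_{L^2(\R^{2n})}\le\int_0^t\Big(\iint|u(s,x)|^2|r_{s,x-y}(y)|^2\dd y\dd x\Big)^{1/2}\dd s .
$$
\end{lemma}

\begin{proof}
By \eqref{frame}, the $s$-derivative of $\langle u(s),e^{\ii\sigma(s)}\pi(\Phi_sz)v(s)\rangle$ has modulus $|h_s(\Phi_sz)|$, where $h_s(x,\xi):=W_{r_{s,x}}u(s)(x,\xi)$. Integrate in $s$, then use Minkowski's inequality and the invariance of $\mu$. The window $r_{s,x}$ does not depend on $\xi$, so the norm of $h_s$ is given by \eqref{planch}.
\end{proof}

Let $V^\varepsilon$ be the convolution of $V$ with an even, compactly supported mollifier of width $\varepsilon$, and let $H^\varepsilon=-\Delta+V^\varepsilon$. By (H), all derivatives of $V^\varepsilon$ of order at least two are bounded, and $\|V-V^\varepsilon\|_\infty\to0$ as $\varepsilon\to0$. In particular, $V^\varepsilon$ is an admissible choice of $V_0$ in (H). We denote its flow by $\Phi^\varepsilon_t=(x^\varepsilon_t,\xi^\varepsilon_t)$. Duhamel's formula gives
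\begin{equation}\label{duh}
\|e^{-\ii tH}f-e^{-\ii tH^\varepsilon}f\|\le|t|\,\|V-V^\varepsilon\|_\infty\|f\| .
\end{equation}

\begin{lemma}\label{packet}
Fix $\varepsilon,T>0$ and $g\in\mathscr S$. The functions $\pi(\Phi^\varepsilon_tz)^*e^{-\ii tH^\varepsilon}\pi(z)g$, with $z\in\R^{2n}$ and $t\in[0,T]$, form a bounded subset of $\mathscr S$.
\end{lemma}

\begin{proof}
For a smooth potential whose derivatives of order at least two are bounded, the propagator acts continuously on $\mathscr S$ \cite{Fu}. By \eqref{frame} for $V^\varepsilon$, the function in question equals, up to a phase, a Schwartz solution of $\ii\partial_tv=(-\Delta+m(t,y))v$ with $v(0)=g$. Here $m$ is real, $|\nabla_ym|\le C|y|$, and the higher $y$-derivatives of $m$ are bounded, all uniformly in $z$ and $t$. Let $N_k(v)=\sum_{|a|+|b|\le k}\|y^a\partial^bv\|$. For $|a|+|b|\le k$ we have $\|[y^a\partial^b,-\Delta+m]v\|\le C_kN_k(v)$. Gronwall's lemma gives $N_k(v(t))\le e^{C_k't}N_k(g)$.
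\end{proof}

\subsection{Necessity}
\begin{proposition}\label{nec}
Assume {\rm(H)}. A measurable set $E\subset\R^n$ that is observable at time $T$ is $T$-thick.
\end{proposition}

\begin{proof}
By \eqref{duh}, $E$ is observable at time $T$ for $H^\varepsilon$ if $\varepsilon$ is small. Take $f=\pi(z)g$ with $g\in\mathscr S$ and $\|g\|=1$. By Lemma \ref{packet}, with constants independent of $z$ and $L$,
$$
1\le C\int_0^T\!\!\int_E(1+|y-x^\varepsilon_t(z)|)^{-n-1}\dd y\dd t\le C\int_0^T|E\cap B(x^\varepsilon_t(z),L)|\dd t+\frac{C'}{L}.
$$
Choose $L=2C'$, and recall that ($\mathbf D_3$) does not depend on the choice of $V_0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s3}

\subsection{From real time to imaginary time}
We use the two-constants theorem in the following form.

\begin{lemma}\label{jensen}
Let $F$ be bounded and continuous on $\{\operatorname{Im}\zeta\le0\}$ and holomorphic in the interior. Let $T,\beta>0$, and let $S\subset[0,T]$ be measurable with $|S|\ge\beta T$. Then, for every $\Lambda\ge1$,
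$$
|F(-\ii T)|^2\le\frac{\Lambda^{2\pi/\beta}}{\pi T}\int_S|F(t)|^2\dd t+\frac1\Lambda\int_\R|F|^2\dd\nu,\qquad \mathrm d\nu(t):=\frac{T\dd t}{\pi(t^2+T^2)} .
$$
\end{lemma}

\begin{proof}
The probability measure $\nu$ is the harmonic measure at $-\ii T$. On $[0,T]$ its density lies between $1/(2\pi T)$ and $1/(\pi T)$, so $\nu(S)\ge\beta/(2\pi)$. Let $w=\Lambda^{2\pi/\beta}$ on $S$ and $w=\Lambda^{-1}$ elsewhere. Then $\int\log w\dd\nu\ge0$. Since $\log|F|$ is subharmonic and bounded above, Jensen's inequality gives
$$
|F(-\ii T)|^2\le\exp\int\log|F|^2\dd\nu\le\exp\int\log(w|F|^2)\dd\nu\le\int w|F|^2\dd\nu .
$$
This is at most the stated bound.
\end{proof}

Under (H$_\infty$), put $Q(y):=\frac12Ay\cdot y$ and $H_Q:=-\Delta+Q\ge0$. Given $E$ and $\delta,T,\beta>0$, define
\begin{equation}\label{G}
S_z:=\{t\in[0,T]:x_t(z)\in E_\delta\},\qquad G:=\{z\in\R^{2n}:|S_z|\ge\beta T\}.
\end{equation}
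The next estimate is the core of the paper.

\begin{proposition}\label{key}
Assume {\rm(H$_\infty$)}. Let $\varphi\in C_c^\infty(B(0,\delta))$ and $\psi:=e^{-TH_Q}\varphi$. There is a bounded function $\kappa\ge0$ on $\R^n$, tending to $0$ at infinity, such that for all $f\in L^2(\R^n)$ and $\Lambda\ge1$,
\begin{equation}\label{keyineq}
\|W_\psi f\|^2_{L^2(G)}\le\frac{\Lambda^{2\pi/\beta}}{T}\int_0^T\!\!\int_{\R^n}\big(\|\varphi\|^2\mathbf 1_E+\kappa\big)|u|^2\dd x\dd t+\frac{\|\varphi\|^2\|f\|^2}{\Lambda}.
\end{equation}
If $V=V_0=0$, one can take $\kappa=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. We apply Lemma \ref{jensen} in each moving frame.} For $\operatorname{Im}\zeta\le0$, put
$$
F(\zeta,z):=\langle e^{-\ii\zeta H_Q}\pi(z)^*f,\varphi\rangle .
$$
Since $H_Q\ge0$, the function $F(\cdot,z)$ satisfies the hypotheses of Lemma \ref{jensen}. Moreover, $F(-\ii T,\cdot)=W_\psi f$, and $F(t,\cdot)=W_{e^{\ii tH_Q}\varphi}f$ for real $t$. By \eqref{moyal}, the latter has norm $\|\varphi\|\|f\|$. Apply Lemma \ref{jensen} with $S=S_z$ and integrate over $z\in G$:
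\begin{equation}\label{k1}
\|W_\psi f\|^2_{L^2(G)}\le\frac{\Lambda^{2\pi/\beta}}{\pi T}\int_0^T\!\!\int\mathbf 1_{E_\delta}(x_t(z))|F(t,z)|^2\dd\mu\dd t+\frac{\|\varphi\|^2\|f\|^2}{\Lambda}.
\end{equation}

\emph{Step 2. We compare $F$ with the solution.} Fix $t\in[0,T]$ and use Lemma \ref{transport} with $v(s)=e^{\ii(t-s)H_Q}\varphi$. Then $r_{s,x}=(Q-m_x)v(s)$. The functions $v(s)$, $0\le s\le t\le T$, are bounded in $\mathscr S$. By the Cauchy--Schwarz inequality in $s$,
\begin{equation}\label{k2}
\int_0^T\big\|\,|W_\varphi u(t)|\circ\Phi_t-|F(t,\cdot)|\,\big\|^2_{L^2(\R^{2n})}\dd t\le\int_0^T\!\!\int\kappa|u|^2\dd x\dd t,
\end{equation}
where
$$
\kappa(x):=C(T,Q,\varphi)\int|Q(y)-m_{x-y}(y)|^2(1+|y|)^{-n-5}\dd y .
$$
The integrand is at most $C(1+|y|)^{-n-1}$. By Taylor's formula and (H$_\infty$), it tends to $0$ for each $y$ as $|x|\to\infty$. Thus $\kappa$ is bounded and tends to $0$ at infinity. It vanishes if $V=V_0=0$.

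\emph{Step 3. We insert the observation.} If $x\in E_\delta$ and $\varphi(y)\ne0$, then $x+y\in E$. So the invariance of $\mu$ and \eqref{planch} give
\begin{equation}\label{k3}
\int\mathbf 1_{E_\delta}(x_t(z))|W_\varphi u(t)(\Phi_tz)|^2\dd\mu=\int_{E_\delta}\!\int|u(t,x+y)|^2|\varphi(y)|^2\dd y\dd x\le\|\varphi\|^2\|u(t)\|^2_{L^2(E)}.
\end{equation}
Now \eqref{keyineq} follows from \eqref{k1}--\eqref{k3}, since $(a+b)^2\le2a^2+2b^2$ and $2<\pi$.
\end{proof}

\subsection{End of the proof}
We need Kovrijkine's form of the Logvinenko--Sereda theorem \cite{Kov}: given $R,\beta>0$, there is $K=K(n,R,\beta)$ such that
\begin{equation}\label{LS}
\|h\|\le e^{KN}\|h\|_{L^2(\Omega)}
\end{equation}
whenever $\Omega\subset\R^n$ fills a fraction at least $\beta$ of every ball of radius $R$, and $h\in L^2(\R^n)$ has its Fourier transform supported in some ball of radius $N\ge1$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
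We take $V_0=0$, so that $x_t(x,\xi)=x+2t\xi$. Clearly $(iii)$ implies $(ii)$. By Proposition \ref{nec} and Lemma \ref{geom}$(i)$, $(ii)$ implies $(i)$. If $E$ is thick and solid, there are $R,\delta>0$ such that every ball of radius $R$ contains a ball of radius $2\delta$ lying in $E$. It remains to deduce \eqref{cost} from this property. Let $T\in(0,1]$. All constants below depend only on $n,R,\delta$.

\emph{Step 1. The slices of $G$ are uniformly thick.} Put $2\beta:=(\delta/R)^n$. The set $E_\delta$ fills a fraction at least $2\beta$ of each ball $B$ of radius $R$. Hence, for every $\xi$,
$$
\int_B|S_{(x,\xi)}|\dd x=\int_0^T|E_\delta\cap(B+2t\xi)|\dd t\ge2\beta T|B| .
$$
Since $|S_z|\le T$, the slice $G_\xi:=\{x:(x,\xi)\in G\}$ satisfies $|G_\xi\cap B|\ge\beta|B|$.

\emph{Step 2. We recover $f$ from $W_\psi f$ on $G$.} Fix $\varphi\in C_c^\infty(B(0,\delta))$ with $\|\varphi\|=1$, and let $\psi=e^{T\Delta}\varphi$. For $N\ge1$, write $\psi=\psi_1+\psi_2$ with $\widehat{\psi_1}=\mathbf 1_{B(0,N)}\widehat\psi$. Then $\|\psi_2\|\le e^{-TN^2}$. Also $\|\psi_1\|\ge c_0>0$, because $T\le1$ and the entire function $\widehat\varphi$ is not identically zero on $B(0,1)$.

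The Fourier transform of $x\mapsto W_{\psi_1}f(x,\xi)$ is a constant multiple of $\widehat f(\eta)\overline{\widehat{\psi_1}(\eta-\xi)}$, which vanishes outside $B(\xi,N)$. Apply \eqref{LS} with $\Omega=G_\xi$, square, and integrate in $\xi$. With \eqref{moyal}, this gives
$$
c_0\|f\|\le e^{KN}\|W_{\psi_1}f\|_{L^2(G)}\le e^{KN}\|W_\psi f\|_{L^2(G)}+e^{KN-TN^2}\|f\| .
$$
Take $N=N_0/T$, where $N_0\ge K+1$ satisfies $e^{-N_0}\le c_0/2$. The last term is then absorbed, and
\begin{equation}\label{recover}
\|f\|^2\le e^{C_1/T}\|W_\psi f\|^2_{L^2(G)} .
\end{equation}

\emph{Step 3. We conclude.} Insert \eqref{keyineq}, with $\kappa=0$ and $\Lambda=2e^{C_1/T}$, into \eqref{recover}. We obtain
$$
\|f\|^2\le T^{-1}\big(2e^{C_1/T}\big)^{1+2\pi/\beta}\int_0^T\!\!\int_E|u|^2\dd x\dd t,
$$
which implies \eqref{cost}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s4}

Proposition \ref{nec} gives necessity in both cases, so only sufficiency remains.

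\subsection{Preliminaries}
The first lemma is the known fact that thick sets are dominating for the Fock space (see \cite{JPR}). We include a short proof.

\begin{lemma}\label{fock}
Let $g_0(y)=\pi^{-n/4}e^{-|y|^2/2}$ and let $G\subset\R^{2n}$ be thick. There is $c>0$ such that $\|W_{g_0}f\|_{L^2(G)}\ge c\|f\|$ for all $f\in L^2(\R^n)$.
\end{lemma}

\begin{proof}
Suppose that $|G\cap B(z,R)|\ge\gamma>0$ for all $z$. Put $e_r(z)=\|W_{g_0}f\|^2_{L^2(B(z,r))}$, and call $z$ good if $e_{2R}(z)\le2\cdot4^ne_R(z)$. Since $\int e_{2R}=4^n\int e_R$, the good points carry at least half of $\int e_R$.

We have $|W_{g_0}f(z+(x,\xi))|=e^{-|x|^2/2}|h_z(x-\ii\xi)|$, where
$$
h_z(\zeta):=\int(\pi(z)^*f)(y)\,g_0(y)e^{y\cdot\zeta}\dd y
$$
is entire. Let $f\ne0$ and the good point $z$ vary. The functions $h_z/\sqrt{e_R(z)}$ are bounded in $L^2$ of the ball of radius $2R$ in $\mathbb C^n$, so they form a normal family there. No limit vanishes identically on the ball of radius $R$, so the zero set of each limit has measure zero. By compactness, the $L^2$ norms of these functions on subsets of that ball of measure at least $\gamma$ have a positive lower bound. Thus $\|W_{g_0}f\|^2_{L^2(G\cap B(z,R))}\ge c'e_R(z)$ for good $z$. Integrate in $z$ and use \eqref{moyal}.
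\end{proof}

The second lemma is a weak form of local smoothing.

\begin{lemma}\label{compact}
Assume {\rm(H)}. Let $\kappa\ge0$ be bounded and tend to $0$ at infinity. If $f_k\rightharpoonup0$ in $L^2(\R^n)$, then $\int_0^T\!\int\kappa|e^{-\ii tH}f_k|^2\dd x\dd t\to0$ for every $T>0$.
\end{lemma}

\begin{proof}
It suffices to treat $\kappa=\mathbf 1_{B(0,R)}$ and $\|f_k\|\le1$. Fix $g\in C_c^\infty(B(0,1))$ with $\|g\|=1$. By \eqref{planch}, $\int_{B(0,R)}|u(t)|^2\le\int_{|x|\le R+1}|W_gu(t)|^2\dd\mu$. For $v\equiv g$, the right side in Lemma \ref{transport} is at most $Ct\|f\|$. Hence
\begin{equation}\label{short}
\int_0^h\!\!\int_{B(0,R)}|u|^2\dd x\dd t\le2\int s_h|W_gf|^2\dd\mu+Ch^3\|f\|^2,
\end{equation}
where $s_h(z):=|\{t\in[0,h]:|x_t(z)|\le R+1\}|$.

We claim that, for small $h$, $s_h(z)\to0$ as $|z|\to\infty$. Suppose that $|x_{t_0}(z)|\le R+1$ for some $t_0\in[0,h]$, and let $\rho=|\xi_{t_0}(z)|$. Since $|\Phi_tw|\le C(1+|w|)$ for $|t|\le1$, the number $\rho$ tends to infinity with $|z|$. For the same reason, $|\ddot x_t|\le C_1\rho$ when $|t-t_0|\le1$ and $\rho\ge R+2$. If $h\le\min\{1,2/C_1\}$, it follows that $|x_t-x_{t_0}|\ge\rho|t-t_0|$ on $[0,h]$. So $s_h(z)\le4(R+1)/\rho$, which proves the claim.

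The functions $W_gf_k$ tend to $0$ pointwise, and are bounded in $L^\infty$ and in $L^2$. Hence $\int s_h|W_gf_k|^2\dd\mu\to0$. Take $h=T/N$ and apply \eqref{short} to the weakly null sequences $e^{-\ii jhH}f_k$, $0\le j<N$. The upper limit of the integral in the statement is then at most $CTh^2$. Let $N\to\infty$.
\end{proof}

\subsection{Sufficiency in case $(A)$}
Let $E$ be solid and $T$-thick. By Lemma \ref{geom}, there are $\delta>0$ and $T'<T$ such that $E_\delta$ is $T'$-thick, say with constants $L,\gamma$. Define $S_z$ and $G$ by \eqref{G}, with $T'$ in place of $T$.

\emph{Step 1. For small $\beta$, the set $G$ is thick in $\R^{2n}$.} The maps $\Phi_{-t}$, $0\le t\le T'$, are uniformly Lipschitz. So there is $R$ such that $\Phi_t(B(w,R))$ contains $B(x_t(w),L)\times B(\xi_t(w),1)$ for all such $t$ and all $w\in\R^{2n}$. Therefore
$$
\int_{B(w,R)}|S_z|\dd z=\int_0^{T'}|\Phi_t(B(w,R))\cap(E_\delta\times\R^n)|\dd t\ge c_n\gamma,
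$$
where $c_n$ is the volume of the unit ball of $\R^n$. Define $\beta$ by $c_n\gamma=2\beta T'|B(w,R)|$. Since $|S_z|\le T'$, we get $|G\cap B(w,R)|\ge\beta|B(w,R)|$.

\emph{Step 2. We choose the window.} The space $e^{-T'H_Q}C_c^\infty(B(0,\delta))$ is dense in $L^2(\R^n)$. Indeed, if $h$ is orthogonal to it, then $e^{-T'H_Q}h$ vanishes on $B(0,\delta)$. After diagonalizing $A$, the kernel of $e^{-T'H_Q}$ is a product of one-dimensional heat and Mehler kernels, so $e^{-T'H_Q}h$ is real analytic. Thus it vanishes identically, and $h=0$.

Let $c$ be given by Lemma \ref{fock}. Choose $\varphi\in C_c^\infty(B(0,\delta))$ such that $\psi=e^{-T'H_Q}\varphi$ satisfies $\|\psi-g_0\|\le c/2$. By \eqref{moyal}, $\|W_\psi f\|_{L^2(G)}\ge\frac c2\|f\|$. Proposition \ref{key}, with $\Lambda$ large, now gives
\begin{equation}\label{weak}
\|f\|^2\le C\int_0^{T'}\!\!\int_E|u|^2\dd x\dd t+C\int_0^{T'}\!\!\int\kappa|u|^2\dd x\dd t .
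\end{equation}

\emph{Step 3. We remove the last term.} This is the compactness--uniqueness argument of Bardos, Lebeau and Rauch \cite{BLR}. For $s\in[T',T]$, let $\mathcal N_s$ be the closed space of all $f$ such that $u=0$ almost everywhere on $(0,s)\times E$. By \eqref{weak} and Lemma \ref{compact}, it contains no infinite orthonormal sequence. These finite-dimensional spaces decrease with $s$, so $\mathcal N_{s_1}=\mathcal N_{s_2}=:\mathcal N$ for some $s_1<s_2$. For $0\le t\le s_2-s_1$ we have $e^{-\ii tH}\mathcal N_{s_2}\subset\mathcal N_{s_1}$. Hence $\mathcal N$ is invariant under the group.

If $\mathcal N\ne\{0\}$, it contains an eigenfunction $w$ of $H$. This function vanishes on $E$, hence on a ball. But a function $w\in H^2_{\rm loc}(\R^n)$ that satisfies $|\Delta w|\le C|w|$ locally and vanishes on a ball is identically zero \cite[Theorem 17.2.6]{Ho}. So $\mathcal N=\{0\}$, and therefore $\mathcal N_T=\{0\}$.

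If \eqref{obs} failed, there would be unit vectors $f_k$ whose observations on $(0,T)\times E$ tend to $0$. Every weak limit point lies in $\mathcal N_T$, so $f_k\rightharpoonup0$. This contradicts \eqref{weak} and Lemma \ref{compact}. \qed

\subsection{Sufficiency in case $(B)$}
We first observe from an enlarged set, and then return to $E$ by a local estimate at fixed energy. The first step is a variant of Prouff's theorem \cite{Pr}. We need it without confinement and with constants that are uniform in the set. Write $P^R:=\{x:\dist(x,P)<R\}$.

\begin{lemma}\label{enlarge}
Assume {\rm(H)}, and let $T,c>0$. There is $R=R(V_0,V_1,T,c)$ such that every closed set $P$ satisfying \eqref{sojourn} also satisfies
$$
\int_0^T\!\!\int_{P^R}|u|^2\dd x\dd t\ge\frac c4\|f\|^2\quad\text{for all }f\in L^2(\R^n).
$$
\end{lemma}

\begin{proof}
Fix $\varepsilon$ with $T^{3/2}\|V-V^\varepsilon\|_\infty\le\sqrt c/4$, and $D$ with $|x^\varepsilon_t(z)-x_t(z)|<D$ for all $z$ and $t\in[0,T]$. Let $u^\varepsilon(t)=e^{-\ii tH^\varepsilon}f$. Fix $g\in C_c^\infty(B(0,1))$ with $\|g\|=1$. By \eqref{moyal}, $K_t:=W_ge^{\ii tH^\varepsilon}W_g^*$ is a contraction on $L^2(\R^{2n})$, and $W_gf=K_tW_gu^\varepsilon(t)$. By Lemma \ref{packet}, its kernel satisfies
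$$
|K_t(z,w)|=|\langle\pi(w)g,e^{-\ii tH^\varepsilon}\pi(z)g\rangle|\le C(1+|w-\Phi^\varepsilon_tz|)^{-2n-2}.
$$
For $R_1>0$, let $b(x,\xi)=\max\{0,1-\dist(x,P^D)/R_1\}$. This function is $R_1^{-1}$-Lipschitz. By Schur's test, $(b\circ\Phi^\varepsilon_t)K_t-K_tb$ has norm at most $C/R_1$, with $C$ independent of $P$. Put $R=D+R_1+2$. Using \eqref{planch}, we find
$$
\|(b\circ\Phi^\varepsilon_t)W_gf\|_{L^2(\R^{2n})}\le\|bW_gu^\varepsilon(t)\|_{L^2(\R^{2n})}+\frac C{R_1}\|f\|\le\|u^\varepsilon(t)\|_{L^2(P^R)}+\frac C{R_1}\|f\| .
$$
Now $b(\Phi^\varepsilon_tz)=1$ whenever $x_t(z)\in P$. By \eqref{sojourn}, the $L^2(0,T)$ norm of the left side is at least $\sqrt c\|f\|$. Choose $R_1$ with $C\sqrt T/R_1\le\sqrt c/4$, and use \eqref{duh} to replace $u^\varepsilon$ by $u$.
\end{proof}

From now on $n=1$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{local}
Let $\ell\ge1$, $I=(-\ell,\ell)$ and $2I=(-2\ell,2\ell)$. Let $J$ be a bounded open interval, and let $\eta,M_0,K,\varepsilon>0$. There is $C>0$ with the following property. Suppose that $p,q\in\R$ satisfy
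\begin{equation}\label{pq}
|q|\le K\quad\text{or}\quad|p|\ge4\ell|q|,
\end{equation}
that $r$ is a real function with $\|r\|_{L^\infty(2I)}\le M_0$, and that $F\subset I$ is measurable with $|F|\ge\eta$. Then every solution $w\in H^1(J;L^2(2I))$ of $\ii w_t=-w_{xx}+(p+qx+r(x))w$ satisfies
\begin{equation}\label{loc}
\|w\|^2_{L^2(J\times I)}\le C\|w\|^2_{L^2(J\times F)}+\varepsilon\big(\|w\|^2_{L^2(J\times2I)}+\|w_t\|^2_{L^2(J\times2I)}\big).
\end{equation}
\end{lemma}

Condition \eqref{pq} excludes the vicinity of turning points where the force is large. Trajectories spend little time there.

\begin{lemma}\label{turn}
Fix $T,\ell>0$. For $\lambda\in\R$ and $K>16$, define the open set
$$
Z_\lambda:=\{a\in\R:|V_0'(a)|>K,\ |V_0(a)-\lambda|<4\ell|V_0'(a)|\}.
$$
Then $|\{t\in[0,T]:x_t(z)\in Z_\lambda\}|\le CK^{-1/2}$, with $C$ independent of $z$, $\lambda$ and $K$.
\end{lemma}

\begin{proof}
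Let $M=\max\{1,\|V_0''\|_\infty\}$. Suppose that $a,b\in Z_\lambda$ and $|a-b|\le K/(2M)$. Between $a$ and $b$, the ratio $V_0'/V_0'(a)$ lies in $[\frac12,\frac32]$. Hence
$$
\tfrac12|V_0'(a)||a-b|\le|V_0(a)-V_0(b)|\le10\ell|V_0'(a)|,
$$
so that $|a-b|\le20\ell$. It follows that
\begin{equation}\label{sparse}
|Z_\lambda\cap Y|\le20\ell(1+2M|Y|/K)\quad\text{for every interval }Y.
\end{equation}

The vector $\Xi(t)=(\xi_t,\dot\xi_t)=(\xi_t,-V_0'(x_t))$ satisfies $|\dot\Xi|\le2M|\Xi|$. Split $[0,T]$ into $C(T,M)$ intervals of length at most $1$, so that on each of them $|\Xi(t)-\Xi(t_0)|\le N/4$. Here $t_0$ is the left endpoint and $N=|\Xi(t_0)|$. Consider one interval during which the trajectory meets $Z_\lambda$. Then $N\ge4K/5$, and one of $|\xi_t|$, $|\dot\xi_t|$ stays above $N/4$ throughout.

In either case $\xi_t$ has at most one zero, and $|\xi_t|\le K^{-1/2}N$ for a time at most $8K^{-1/2}$. Thus $x_t$ is monotone on each of at most two subintervals, and its range has length at most $3N$. By \eqref{sparse} and $\dot x_t=2\xi_t$, the time spent in $Z_\lambda$ is at most
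$$
8K^{-1/2}+\frac{20\ell(1+6MN/K)}{K^{-1/2}N}\le CK^{-1/2}.
$$
Summing over the intervals finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of sufficiency in case $(B)$}]
\emph{Step 1. We fix the constants.} Lemma \ref{geom} provides $T'<T$ and $L,\eta,c>0$ such that, during $[0,T']$, every trajectory spends time at least $2c$ in $P=\{x:|E\cap B(x,L)|\ge\eta\}$. Let $R$ be given by Lemma \ref{enlarge} for $T'$ and $c$, and put $\ell=L+R+1$. By Lemma \ref{turn}, we can fix $K$ so that, for every $\lambda\in\R$, every trajectory spends time at least $c$ in the closed set $P_\lambda:=P\setminus Z_\lambda$.

\emph{Step 2. We prove an estimate at energy $\lambda$.} Let $\{a_j\}$ be a maximal $1$-separated subset of $P_\lambda$. The intervals $a_j+I$ cover $P_\lambda^R$, and $|E\cap(a_j+I)|\ge\eta$. Each point lies in at most $4\ell+1$ of the intervals $a_j+2I$.

For $h\in D(H)$, the function $w(t,x)=(e^{-\ii t(H-\lambda)}h)(a_j+x)$ solves the equation of Lemma \ref{local}, with
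$$
p=V_0(a_j)-\lambda,\qquad q=V_0'(a_j),\qquad r=m_{a_j}.
$$
The functions $m_{a_j}$ are uniformly bounded on $2I$, and \eqref{pq} holds because $a_j\notin Z_\lambda$. Sum \eqref{loc} over $j$, with $J=(0,T')$, and apply Lemma \ref{enlarge} to $P_\lambda$. For every $\varepsilon>0$, we obtain $C_\varepsilon$, independent of $\lambda$ and $h$, such that
\begin{equation}\label{energy}
\|h\|^2\le C_\varepsilon\int_0^{T'}\|e^{-\ii tH}h\|^2_{L^2(E)}\dd t+\varepsilon\big(\|h\|^2+\|(H-\lambda)h\|^2\big).
\end{equation}

\emph{Step 3. We integrate over the energies.} As in \cite{BZ04}, we take a Fourier transform in time. Fix $\chi\in C_c^\infty(0,T-T')$ with $\|\chi\|=1$, and put $f_\lambda=\int\chi(s)e^{\ii\lambda s}u(s)\dd s\in D(H)$. Plancherel's theorem gives
$$
\int\|f_\lambda\|^2\dd\lambda=2\pi\|f\|^2,\qquad\int\|(H-\lambda)f_\lambda\|^2\dd\lambda=2\pi\|\chi'\|^2\|f\|^2,
$$
and
$$
\int\!\!\int_0^{T'}\|e^{-\ii tH}f_\lambda\|^2_{L^2(E)}\dd t\dd\lambda=2\pi\int_0^{T'}\!\!\int|\chi(s)|^2\|u(t+s)\|^2_{L^2(E)}\dd s\dd t\le2\pi\int_0^T\|u(t)\|^2_{L^2(E)}\dd t .
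$$
Take $h=f_\lambda$ in \eqref{energy}, with $\varepsilon(1+\|\chi'\|^2)=\frac12$, and integrate in $\lambda$. This yields \eqref{obs}, and Theorem \ref{thm2} is proved.
\end{proof}

\section{Further results for power potentials and tori}\label{s5}

\subsection{Proof of Theorem \ref{thm3}}
Apply case $(A)$ of Theorem \ref{thm2}. Parts $(i)$ and $(ii)$ follow from Lemma \ref{geom}$(i)$, since $\nabla V_0$ is bounded when $\alpha\le1$. For $\alpha=2$, the solution of \eqref{flow} is $x_t=x\cos2t+\xi\sin2t$, which gives $(iii)$. \qed

\subsection{Proof of Theorem \ref{thm4}}
By case $(B)$ of Theorem \ref{thm2}, we must show that $T$-thickness is equivalent to \eqref{dens}. Let $X(z)$ be the interval $\{x_t(z):0\le t\le T\}$.

\emph{Step 1. $E$ is $T$-thick if and only if}
\begin{equation}\label{Xdens}
\liminf_{|z|\to\infty}\frac{|E\cap X(z)|}{|X(z)|}>0 .
\end{equation}
Let $z_k=(a_k,\xi_k)$ tend to infinity. Then $N_k:=|\xi_k|+|V_0'(a_k)|\to\infty$. Put $y_k(t)=(x_t(z_k)-a_k)/N_k$. Along a subsequence, $y_k$ converges in $C^1[0,T]$ to a nonconstant analytic function $y$. For $\alpha=2$ this is clear from the explicit flow. For $\alpha<2$, Gronwall's lemma gives $|x_t(z_k)-a_k|\le CN_k$, and hence
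\begin{equation}\label{force}
|V_0'(x_t(z_k))-V_0'(a_k)|\le CN_k^{\alpha-1}=o(N_k).
\end{equation}
So in this case $y$ is a nonconstant polynomial of degree at most two.

We may also assume that $\mathbf 1_E(a_k+N_k\,\cdot)$ converges weak-$*$ in $L^\infty(\R)$ to some $b\ge0$. Change variables away from the finitely many critical points of $y$. For every $L>0$, this gives
$$
\int_0^T|E\cap B(x_t(z_k),L)|\dd t=\int_{-L}^L\int_0^T\mathbf 1_E\big(a_k+N_ky_k(t)+s\big)\dd t\dd s\longrightarrow2L\int_0^Tb(y(t))\dd t .
$$
Meanwhile, the quotient in \eqref{Xdens} tends to the mean of $b$ over $y([0,T])$. The two limits vanish simultaneously. Thus, for any $L$, \eqref{Xdens} is equivalent to \eqref{Tthick} for large $|z|$. It forces $|E|>0$, so bounded sets of $z$ are handled by increasing $L$.

\emph{Step 2. \eqref{Xdens} implies \eqref{dens}.} Take $z=\Phi_{-T/2}(r,0)$. If $\alpha=2$, then $X(z)=I_T(r)$. If $\alpha<2$, the estimate \eqref{force}, applied from the point $(r,0)$, gives
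$$
x_t(z)=r-(\alpha+o(1))\,|r|^{\alpha-1}(t-T/2)^2\sgn r\quad\text{as }|r|\to\infty .
$$
So $X(z)$ and $I_T(r)$ differ by a set of measure $o(|I_T(r)|)$.

\emph{Step 3. \eqref{dens} implies \eqref{Xdens}.} Let $r=x_{t_0}(z)$ be a point of $X=X(z)$ of largest modulus. By reflection we may assume $r>0$. Then $X\subset[-r,r]$, and $r\to\infty$ as $|z|\to\infty$, because $|X|\to\infty$ by Step 1.

Let $\alpha=2$. It suffices to show that $I_T(r)\subset X$, since $|X|\le2r$. This is clear for $T\ge\pi$. For $T<\pi$, since $t_0$ is a maximum point, there is a choice of sign such that $t_0\pm T/2\in[0,T]$ and $\pm\xi_{t_0}\le0$. Then $x_{t_0\pm T/2}=r\cos T\pm\xi_{t_0}\sin T\le r\cos T$, as required.

Let $\alpha<2$, and suppose first that $X\subset I_T(r)$. Then $\ddot x_t=-(2\alpha+o(1))r^{\alpha-1}$ on $[0,T]$, so
$$
2|X|\ge|x_0-2x_{T/2}+x_T|=(2+o(1))\,d_Tr^{\alpha-1}.
$$
Thus $X$ fills a fraction $1-o(1)$ of $I_T(r)$, and \eqref{dens} applies.

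Otherwise $I_T(r)\subset Y:=X\cap[r/2,r]$ for large $r$, and $|Y|\ge|X|/4$. Put $r_0=r$, and let $r_{j+1}$ be the left endpoint of $I_T(r_j)$. These adjacent intervals have decreasing lengths, so those contained in $Y$ cover at least half of $Y$. Applying \eqref{dens} to each of them gives \eqref{Xdens}. \qed

\subsection{Proof of Theorem \ref{thm5}}
The lift $E\subset\R^n$ of $\omega$ satisfies the last hypothesis of Theorem \ref{thm1}. Let $f$ be a trigonometric polynomial, and regard $v=e^{\ii t\Delta}f$ as a periodic function on $\R^n$. Fix $\chi\in C_c^\infty(\R^n)$ with $\|\chi\|=1$, and put $\chi_k=k^{-n/2}\chi(\cdot/k)$. Since $\|(\ii\partial_t+\Delta)(\chi_kv)\|=O(1/k)$, Duhamel's formula gives $\|e^{\ii t\Delta}(\chi_kf)-\chi_kv(t)\|=O(1/k)$ on $[0,1]$. For a bounded periodic function $h$, the integral $\int|\chi_k|^2h$ tends to the mean of $h$. Apply \eqref{cost} to $\chi_kf$ and let $k\to\infty$. This proves the inequality for $f$, and the general case follows by density. \qed

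\appendix
\section{A local estimate: proof of Lemma \ref{local}}\label{app}

The division into forbidden, allowed and turning regions follows \cite{CLL,Wa}, as does the use of compactness in the last region. The unique continuation property in Case 3 is a local version of \cite[Proposition 5.3]{CLL}. We give complete proofs.

Let $p_0\ge\max\{1,4\ell K\}$, to be chosen below. If $|p|\ge p_0$, then \eqref{pq} gives $|p|\ge4\ell|q|$, so $|qx|\le|p|/2$ on $2I$. For almost every $t$, we have $w(t)\in H^2(2I)$ and
\begin{equation}\label{ode}
-w''+(p+qx)w=h,\qquad h:=\ii w_t-rw .
\end{equation}
In Cases 1 and 2 we work at such a time, and the constants depend only on $\ell,\eta,M_0$.

\smallskip
\emph{Case 1. $p\ge p_0$.} Let $\chi\in C_c^\infty(2I)$ be real, with $\chi=1$ on $I$. Testing \eqref{ode} against $\chi^2w$ gives
$$
\int|(\chi w)'|^2+\int(p+qx)|\chi w|^2=\operatorname{Re}\int\chi^2h\overline w+\int|\chi'w|^2 .
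$$
Hence $\|w\|^2_{L^2(I)}\le Cp_0^{-1}\big(\|w\|^2_{L^2(2I)}+\|w_t\|^2_{L^2(2I)}\big)$.

\smallskip
\emph{Case 2. $p\le-p_0$.} Put $k(x)=(-p-qx)^{1/2}$ and $S(x)=\int_0^xk$. Then $|p|/2\le k^2\le3|p|/2$. The functions $e_\pm=k^{-1/2}e^{\pm\ii S}$ have a Wronskian of modulus $2$, and they solve
$$
e''+(k^2-\rho)e=0,\qquad\rho:=\frac{5q^2}{16k^4}\in[0,1].
$$
By \eqref{ode}, $w''+(k^2-\rho)w=-h-\rho w$. Variation of constants gives $w=w_0+w_1$ on $I$, where
$$
w_0=c_+e_++c_-e_-,\qquad\|w_1\|_{L^2(I)}\le C|p|^{-1/2}\big(\|w\|_{L^2(I)}+\|w_t\|_{L^2(I)}\big).
$$
Let $\mathcal E=|c_+|^2+|c_-|^2$. For some real $\theta$, we have $k|w_0|^2=\mathcal E+2|c_+c_-|\cos(2S+\theta)$. Therefore
$$
\tfrac12\mathcal E\sin^2(2S+\theta)\le k|w_0|^2\le2\mathcal E .
$$
For $0<s<1$, the set $\{x\in I:|\sin(2S+\theta)|\le s\}$ consists of at most $C|p|^{1/2}$ intervals, each of length at most $Cs|p|^{-1/2}$. Fix $s=s(\ell,\eta)$ so that its measure is at most $\eta/2$. Integrating over the rest of $F$ gives $\|w_0\|_{L^2(I)}\le C\|w_0\|_{L^2(F)}$. Consequently
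$$
\|w\|^2_{L^2(I)}\le C\|w\|^2_{L^2(F)}+Cp_0^{-1}\big(\|w\|^2_{L^2(I)}+\|w_t\|^2_{L^2(I)}\big).
$$

Now fix $p_0$ so large that $Cp_0^{-1}\le\varepsilon$ in both cases. Integration over $J$ proves \eqref{loc} for $|p|\ge p_0$.

\smallskip
\emph{Case 3. $|p|<p_0$.} By \eqref{pq}, the potentials $U=p+qx+r$ are now uniformly bounded on $2I$. If \eqref{loc} fails, there are $U_j$, $F_j$ and solutions $w_j$ with
$$
\|w_j\|_{L^2(J\times I)}=1,\qquad\|w_j\|_{L^2(J\times F_j)}\to0,\qquad\|\partial_tw_j\|^2_{L^2(J\times I)}\le1/\varepsilon .
$$
By the equation, $w_j$ is bounded in $L^2(J;H^2(I))$, hence in $H^1(J\times I)$. Along a subsequence, $w_j\to w$ in $L^2(J\times I)$, while $U_j\rightharpoonup U$ and $\mathbf 1_{F_j}\rightharpoonup b$ weak-$*$ in $L^\infty(I)$. Then $w$ has norm one and solves $\ii w_t=-w_{xx}+U(x)w$. Moreover, $\int_Ib\ge\eta$ and $\iint b|w|^2=0$. So $w=0$ almost everywhere on $J\times F_*$, where $F_*=\{b>0\}$ has positive measure.

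We show that $w=0$, which is a contradiction. Let $\chi\in C_c^\infty(J)$ be of Gevrey class $3/2$, that is, $|\chi^{(j)}|\le C^{j+1}(j!)^{3/2}$ for all $j$. The functions $y_j(x)=\int_Jw(t,x)\chi^{(j)}(t)\dd t$ satisfy
$$
y_j''-Uy_j=\ii y_{j+1},\qquad\|y_j\|_{L^1(I)}\le C^{j+1}(j!)^{3/2}.
$$
They are of class $C^1$ and vanish almost everywhere on $F_*$. Hence $y_j(x_0)=y_j'(x_0)=0$ for all $j$ at a density point $x_0\in I$ of $F_*$. The Cauchy kernel of $\partial_x^2-U$ is bounded by $C|x-s|$ on $I\times I$. Therefore
$$
|y_j(x)|\le C\Big|\int_{x_0}^x|x-s|\,|y_{j+1}(s)|\dd s\Big| .
$$
Iterating $j$ times, we obtain
$$
\sup_I|y_0|\le\frac{C^j(2\ell)^{2j-1}}{(2j-1)!}\|y_j\|_{L^1(I)}\longrightarrow0\quad\text{as }j\to\infty .
$$
Thus $y_0=0$. Since such functions $\chi$ are dense in $L^2(J)$, it follows that $w=0$. \qed

\begin{thebibliography}{99}
\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, SIAM J. Control Optim. 30 (1992), 1024--1065.
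\bibitem{BZ04} N. Burq and M. Zworski, Geometric control in the presence of a black box, J. Amer. Math. Soc. 17 (2004), 443--471.
\bibitem{BZ19} N. Burq and M. Zworski, Rough controls for Schr\"odinger operators on 2-tori, Ann. H. Lebesgue 2 (2019), 331--347.
\bibitem{CLL} L. Chen, H. Liu and H. Liu, Observable sets for the Schr\"odinger equation with potential $|x|$, arXiv:2610.09850.
\bibitem{EV} M. Egidi and I. Veseli\'c, Sharp geometric condition for null-controllability of the heat equation on $\R^d$ and consistent estimates on the control cost, Arch. Math. 111 (2018), 85--99.
\bibitem{Fu} D. Fujiwara, A construction of the fundamental solution for the Schr\"odinger equation, J. Analyse Math. 35 (1979), 41--96.
\bibitem{GK} W. Green and P. Kleinhenz, Observability of Schr\"odinger equations in Euclidean space, arXiv:2604.11695.
\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators III, Springer, 1985.
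\bibitem{HWW} S. Huang, G. Wang and M. Wang, Observable sets, potentials and Schr\"odinger equations, Comm. Math. Phys. 395 (2022), 1297--1343. Theorem numbers refer to the preprint arXiv:2003.11263.
\bibitem{Ja} S. Jaffard, Contr\^ole interne exact des vibrations d'une plaque rectangulaire, Portugal. Math. 47 (1990), 423--429.
\bibitem{JPR} S. Janson, J. Peetre and R. Rochberg, Hankel forms and the Fock space, Rev. Mat. Iberoamericana 3 (1987), 61--138.
\bibitem{KKI} K. Kato, M. Kobayashi and S. Ito, Estimates on modulation spaces for Schr\"odinger evolution operators with quadratic and sub-quadratic potentials, J. Funct. Anal. 266 (2014), 733--753.
\bibitem{KT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005), 217--284.
\bibitem{Kom} V. Komornik, On the exact internal controllability of a Petrowsky system, J. Math. Pures Appl. 71 (1992), 331--342.
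\bibitem{Kov} O. Kovrijkine, Some results related to the Logvinenko--Sereda theorem, Proc. Amer. Math. Soc. 129 (2001), 3037--3047.
\bibitem{LM} K. Le Balc'h and J. Martin, Observability estimates for the Schr\"odinger equation in the plane with periodic bounded potentials from measurable sets, arXiv:2304.08050.
\bibitem{LY1} K. Le Balc'h and J. Yu, Application of uncertainty principles for decaying densities to the observability of the Schr\"odinger equation, arXiv:2602.18371.
\bibitem{LY2} K. Le Balc'h and J. Yu, Quantitative observability of the Schr\"odinger equation in the torus from open sets, arXiv:2605.02480.
\bibitem{MP} J. Martin and K. Pravda-Starov, Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations, J. Evol. Equ. 21 (2021), 1059--1087.
\bibitem{Ma} K. Masuda, A unique continuation theorem for solutions of the Schr\"odinger equations, Proc. Japan Acad. 43 (1967), 361--364.
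\bibitem{Mi} L. Miller, How violent are fast controls for Schr\"odinger and plate vibrations?, Arch. Ration. Mech. Anal. 172 (2004), 429--456.
\bibitem{Ph} K. D. Phung, Observability and control of Schr\"odinger equations, SIAM J. Control Optim. 40 (2001), 211--230.
\bibitem{Pr} A. Prouff, Observability of the Schr\"odinger equation with subquadratic confining potential in the Euclidean space, arXiv:2307.00839.
\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics II, Academic Press, 1975.
\bibitem{SSY} P. Su, C. Sun and X. Yuan, Quantitative observability for one-dimensional Schr\"odinger equations with potentials, arXiv:2309.00963.
\bibitem{Ta} M. T\"aufer, Controllability of the Schr\"odinger equation on unbounded domains without geometric control condition, ESAIM Control Optim. Calc. Var. 29 (2023).
\bibitem{WWZZ} G. Wang, M. Wang, C. Zhang and Y. Zhang, Observable set, observability, interpolation inequality and spectral inequality for the heat equation in $\R^n$, J. Math. Pures Appl. 126 (2019), 144--194.
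\bibitem{Wa} Y. Wang, Observable sets for one-dimensional Schr\"odinger equations with subquadratic power potentials, arXiv:2611.32222.
\end{thebibliography}

\end{document}
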